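\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]

\title[Non-uniqueness of 2D self-similar solutions]{Non-uniqueness of forward self-similar solutions to the two-dimensional Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

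\begin{document}

\begin{abstract}
For every integer $k$ we construct a $(-1)$-homogeneous initial velocity, smooth away from the origin, for which the unforced two-dimensional Navier-Stokes equations have at least $k$ smooth forward self-similar solutions. This answers a question of Albritton, Guillod, Korobkov and Ren, and proves the planar form of the conjecture of Jia and \v{S}ver\'ak on scale-invariant solutions. The proof uses no computer assistance. The datum is a strong point vortex together with thin radial streaks. We first arrange the streaks at finitely many nested scales, so that one stream tube of the inviscid profile widens. A small vortex dipole can then stand still in this tube. Viscosity makes its vorticity leak at an exponentially small rate, and we replace the loss by an exponentially small change of the datum. Different positions of the dipole give different solutions with the same datum.
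\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Introduction}
This paper concerns the Cauchy problem
\begin{equation}\label{eq:NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla\mathfrak p=0,\quad \nabla\cdot u=0\quad\text{in }\R^2\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}
If $u$ is a solution, so is $\lambda u(\lambda x,\lambda^2t)$, with datum $\lambda u_0(\lambda x)$. A solution fixed by all these dilations is called \emph{self-similar}. It has the form $u=t^{-1/2}U(x/\sqrt t)$, and its profile solves the Leray equations
\begin{equation}\label{eq:Leray}
-\Delta U-\tfrac12U-\tfrac12y\cdot\nabla U+U\cdot\nabla U+\nabla\Pi=0,\qquad\nabla\cdot U=0 .
\end{equation}
Its datum is homogeneous of degree $-1$, and gives the behaviour of $U$ at infinity. Such data have infinite energy near the origin, so the uniqueness theory for finite energy does not apply to them. The basic question is whether the datum determines the profile.

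\subsection{Previous results}
For small data, perturbation theory gives a unique small solution \cite{CP}. In three dimensions, Jia and \v{S}ver\'ak \cite{JS14} constructed self-similar solutions for large data. They conjectured that these are not unique, and showed how this could lead to non-uniqueness of Leray-Hopf solutions \cite{JS15}; see \cite{GS} for numerical evidence. Unstable self-similar profiles have since been obtained with an external force \cite{ABC}, and without force by computer-assisted arguments \cite{HWY,CIJP}. An analytic proof of Leray-Hopf non-uniqueness, for data which are not homogeneous, is given in \cite{HQSZ}.

In the plane, Gallay and Wayne \cite{GW} proved that a point vortex of any strength has only one solution with integrable vorticity, the Lamb-Oseen vortex. Existence for general large homogeneous data is due to Albritton, Guillod, Korobkov and Ren \cite{AGKR} and to Gui, Liu and Xie \cite{GLX1}. It was extended to rough discretely self-similar data in \cite{GLX2}. Question (Q2) of \cite{AGKR} asks whether the planar self-similar solutions are unique, and that paper presents numerical evidence for three solutions when $u_0=-\sigma x_1x/|x|^3$ and $39.2\lesssim\sigma\le80$. The planar non-uniqueness theorems of \cite{CL,MNY} concern the torus, and solutions which are not self-similar.

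\subsection{Main results}
We write $\theta$ for the polar angle, $x^\perp=(-x_2,x_1)$ and $\br y=(1+|y|^2)^{1/2}$.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $\varepsilon>0$. There exist constants $c,\alpha_0>0$ and a function $f_*\in C^\infty(\mathbb S^1)$ with $\|f_*\|_{L^2}<\varepsilon$ such that the following holds. For every $\alpha\ge\alpha_0$ there is $f\in C^\infty(\mathbb S^1)$, with zero mean and $\|f-f_*\|_{C^2}\le e^{-c\alpha}$, for which the divergence-free datum
\begin{equation}\label{eq:datum}
u_0(x)=\alpha\,\frac{x^\perp+f(\theta)\,x}{|x|^2}
\end{equation}
has at least $k$ distinct self-similar solutions of \eqref{eq:NS}. Their profiles are smooth and satisfy
\begin{equation}\label{eq:decay}
|U-e^\Delta u_0|\le C\br y^{-2},\qquad \nabla(U-e^\Delta u_0)\in L^2(\R^2),
\end{equation}
where $C$ depends on the datum.
\end{theorem}

\begin{remark}
By \eqref{eq:decay}, $\|u(t)-e^{t\Delta}u_0\|_{L^p}\le Ct^{1/p-1/2}$ for $1<p\le\infty$, and our solutions are energy perturbed solutions in the sense of \cite[Definition 1.1]{GLX2}. Hence uniqueness fails in the existence theorems of \cite{AGKR,GLX1} and, for every scaling factor, in that of \cite{GLX2}.
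\end{remark}

\begin{remark}
After division by $\alpha$, the datum is within $C\varepsilon$ of a point vortex in $L^{2,\infty}$. So the uniqueness in \cite{GW} is not stable in this norm, uniformly in the circulation. Moreover, the solutions $u(\cdot,1+t)$ have smooth data which differ by fields of finite energy, and their mutual $L^2$ distances are constant in time. Thus the far field of a smooth datum does not determine its large time behaviour.
\end{remark}

\begin{remark}
The function $f$ is not explicit and $\alpha_0$ is very large. We do not prove the particular bifurcation computed in \cite{AGKR}, and we make no claim about stability.
\end{remark}

\subsection{Main difficulties and the key ideas of the proof}
Put $\nu=1/\alpha$, and replace $U$ by $\sqrt\nu\,U(\cdot/\sqrt\nu)$. With $\Omega=\curl U$ and $W=U-y/2$, the Leray equations become
\begin{equation}\label{eq:vort}
\cL_W\Omega:=\nu\Delta\Omega-\Div(W\Omega)=0,\qquad \Div W=-1 .
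\end{equation}
For $\nu=0$ these are the steady Euler equations $W\cdot\nabla W+\nabla P=0$ with a uniform sink. The fluid enters from infinity, and $f$ prescribes the Bernoulli function $P+\frac12|W|^2$ on each streamline. The point vortex corresponds to $V_0=y^\perp/|y|^2-y/2$.

\textbf{A dipole at rest.} Two opposite vortices at a small distance $d$ can swim against the stream with exactly its speed. They keep their distance only where the neighbouring streamlines are parallel, that is, where $\Div(W/|W|)=0$. For $V_0$ this quantity is negative everywhere. The first difficulty is therefore to find an inviscid flow with a stream tube which widens.

\textbf{A widening stream tube.} The speed $|V_0|$ is smallest on the circle $|y|=\sqrt2$, which we call the throat. A thin streak with a suitably lowered Bernoulli constant almost stops there. It widens if the number $K=\frac12\partial_l^2|W|^2$, where $l$ is arclength, exceeds $1$ at the throat. For $V_0$ one has $K=\frac12$. However, a band of slow streaks changes the pressure around it. We show that a band changes $K$ by an amount which is small but independent of the width of the band. Finitely many bands, at widely separated scales, then raise $K$ above $1$.

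\textbf{Balancing the viscous leak.} For $\nu>0$ each vortex has a Gaussian core and loses circulation at a rate $O(e^{-c/\nu})$. Since the flow contracts area, each vortex attracts a whole sector of streamlines from infinity. An exponentially small change of the datum in this sector replaces the loss. Dipoles on different streamlines use disjoint sectors, so one datum can sustain any one of $k$ dipoles. The solutions are found by Leray-Schauder degree.

Several tools are borrowed. The splitting of the vorticity into viscous cores follows Gallay \cite{Ga}, and weights depending on the stream function appear in \cite{GaS}. We identify the Gaussian through the logarithmic Sobolev inequality, as in \cite{CaL}; compare \cite{GGL}. A maximum principle for the Bernoulli function of forward profiles is used in \cite{AGKR}. The estimate of exit times is a standard argument from \cite{FW}.

\subsection{Organization of the paper}
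Section \ref{sec:model} treats a model for the flow near the throat, and Section \ref{sec:inviscid} transfers the result to inviscid flows. Section \ref{sec:viscous} sets up the viscous fixed point problem and deduces Theorem \ref{thm:main} from a priori estimates, which are proved in Section \ref{sec:apriori}. Two lemmas are proved in Appendix \ref{sec:app}.

We identify $\R^2$ with $\mathbb C$ and put $\rho=|y|$. We fix a smooth nondecreasing function $H$ with $H=0$ on $(-\infty,0]$ and $H=1$ on $[1,\infty)$.

\section{A model for the flow near the throat}\label{sec:model}

Let $\zeta=x+in$. In this section and the next, the exponent $p$ takes the values $9/5$ and $9/4$, and $Y=L^{9/5}\cap L^{9/4}$. For $g\in Y$ let $\cC g=(2\pi\zeta)^{-1}*g$, so that $2\partial_{\bar\zeta}\cC g=g$. The function $\cC g$ is H\"older continuous and vanishes at infinity. For every $\sigma>0$,
\begin{equation}\label{eq:CZ}
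\|\nabla\cC g\|_{L^p}\le C_0\|g\|_{L^p},\qquad \|\cC g\|_{L^\infty}\le C\sigma^2\|g\|_\sigma,\qquad \|g\|_\sigma:=\sum_p\sigma^{-1-2/p}\|g\|_{L^p}.
\end{equation}
Let $X=\cC Y$, normed by $\|g\|_Y$, and put $\mu_0=1/(100C_0)$.

The data of the model are smooth functions $a(n)\ge0$ and $\beta(n)$, where $a$ has compact support. For $w\in X$ put
\[
Q=\tfrac12(x+n)^2+2\re w,\qquad u=\sqrt{Q+\beta},
\]
and assume that $Q+\beta>0$ on $\R\times\supp a$. Define
\begin{equation}\label{eq:phi}
\phi[w]=\frac{a(n)}{u}\lim_{R\to\infty}R^{\sqrt2}\exp\Big(-\int_{-R}^x\frac{dx'}{u}\Big),\qquad g[w]=\partial_x\phi=-\frac\phi u-\frac{\phi\,\partial_xQ}{2u^2}.
\end{equation}
Here $u$ and $\phi$ will be the rescaled speed and volume fraction of the slow fluid. We have $\phi\le C\br x^{\sqrt2-1}$ and $\frac95(2-\sqrt2)>1$, so $g$ is a smooth map from an open subset of $X$ to $Y$. The model is the equation
\begin{equation}\label{eq:model}
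w=\cC g[w].
\end{equation}
A solution is \emph{nondegenerate} if $I-\cC g'[w]$ is invertible on $X$. The goal of this section is the following statement.

\begin{proposition}\label{pro:model}
There exist $c_0,\delta>0$, a smooth function $\beta$ which is constant near $0$, and a continuous path $(a_t,w_t)$, $0\le t\le1$, with $a_0=0$, $w_0=0$ and $\supp a_t$ in a fixed compact subset of $\R\setminus\{0\}$, such that:
\begin{itemize}
\item[(i)] $w_t$ solves \eqref{eq:model} with data $(a_t,\beta)$, and $u^2\ge c_0$, $\phi/u^2\le\mu_0$ on $\R\times\supp a_t$;
\item[(ii)] no other solution $w\in X$ with these data satisfies $\|w-w_t\|_{L^\infty}\le\delta$;
\item[(iii)] for $t=1$ one has $u^2\ge c_0$ on $n=0$, and there are $x_2<x_1$ with $\partial_xu(x_1,0)<-1<\partial_xu(x_2,0)$.
\end{itemize}
\end{proposition}

A \emph{state} is a nondegenerate solution with $0\notin\supp a$ and $\sup\phi/u^2<\mu_0$, such that $Q(\cdot,0)$ attains its minimum at a single point $x_0$, and $Q_{xx}(x_0,0)>0$. Note that $w$ is holomorphic near the real axis. To a state we attach the numbers
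\[
K=\tfrac12Q_{xx}(x_0,0),\qquad L=\tfrac12Q_{xn}(x_0,0),\qquad \lambda=L/K,\qquad m=K^{-1/2},
\]
and the functions
\[
h(s)=\frac{(\sqrt{1+s^2}-s)^m}{\sqrt{1+s^2}},\qquad J(n)=\frac1{2\pi}\int_\R\frac{h'''(s)\,ds}{(\lambda-i)n-s}.
\]

\begin{lemma}[Adding one band]\label{lem:band}
Let $0\le b\in C_c^\infty(\R\setminus\{0\})$. There are $\epsilon_0$ and $C$, depending only on $b$, with the following property. If $0<\epsilon\le\epsilon_0$, every state with $K\in[\frac12,1]$ and $\lambda\in[\frac12,2]$ can be joined to a new state whose numbers satisfy
\begin{equation}\label{eq:step}
\Big|(K'-iL')-(K-iL)-\epsilon\int bJ\,dn\Big|\le C\epsilon^2 .
\end{equation}
The path consists of nondegenerate solutions with $\sup\phi/u^2<\mu_0$. Along it, $a$ and $\beta$ are unchanged on the old support, and $Q+\beta>0$ on the new one.
\end{lemma}

\begin{proof}
We add a band of width $\sigma\to0$. Constants $C$ depend only on $b$, while terms $o(1)$ may depend on the state.

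\textbf{Step 1: The new band.} For small $n$, the function $Q(\cdot,n)$ has a single minimum point $x(n)=x_0-\lambda n+O(n^2)$. For $n\in\sigma\supp b$ set $\beta(n)=K\sigma^2-Q(x(n),n)$. On this set choose $a(n)$ so that $\phi[w](x(n),n)=\epsilon\sigma^2b(n/\sigma)$. Write $g=g_{\rm old}+g_{\rm new}$ for the contributions of the old support and of the new band, and put $\xi=(x-x(n))/\sigma$.

On a neighbourhood of $x_0$ independent of $\sigma$, the ratio $u^2/(K\sigma^2\br\xi^2)$ is within $10^{-3}$ of $1$. Since $m\le\sqrt2$, we get there $\phi\le C\epsilon\sigma^2\br\xi^{0.42}$ and $|\partial_xQ|\le Cu$. On the rest of the band the same bounds, and $u\ge c\sigma\br\xi$, hold with constants depending on the state. There $|\xi|\to\infty$, so a small power of $\br\xi$ absorbs these constants. Hence, for small $\sigma$,
\begin{equation}\label{eq:band}
\phi/u^2\le C\epsilon\br\xi^{-1.57},\qquad |g_{\rm new}[w]|\le C\epsilon\sigma\br\xi^{-0.57},\qquad\int u^{-3}dx\le C\sigma^{-2}.
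\end{equation}
Note that $0.57\cdot\frac95>1$. By dominated convergence,
\begin{equation}\label{eq:bandlim}
\sigma^{-1}g_{\rm new}[w](x_0+\sigma\zeta)\to\epsilon\,b(n)h'(x+\lambda n)\quad\text{in }Y .
\end{equation}
A change of $w$ of size $s\sigma^2$ in $L^\infty$, with $s$ small, changes $\log u$ and $\log\phi$ by $O(s)$, by the last bound in \eqref{eq:band}. Together with \eqref{eq:CZ}, this shows that the map $\tilde g\mapsto g_{\rm new}[w+\cC\tilde g]$ is bounded by $C\epsilon$, and has Lipschitz constant $C\epsilon$, on a fixed small ball of the norm $\|\cdot\|_\sigma$.

\textbf{Step 2: The contraction.} We seek the new solution as $w+w'$ with $w'=\cC g_1+w_2$, where $g_1$ is supported in the new band and
\[
g_1=g_{\rm new}[w+w'],\qquad w_2=(I-\cC g_{\rm old}'[w])^{-1}\cC\big(g_{\rm old}[w+w']-g_{\rm old}[w]-g'_{\rm old}[w]w_2\big).
\]
Use the norm $\|g_1\|_\sigma+\sigma^{-2.3}\|w_2\|_X$. On the old support, H\"older's inequality bounds $\cC g_1$ and its gradient by a constant times $\sigma^{4/9}\|g_1\|_{L^{9/5}}\le\sigma^{2.5}\|g_1\|_\sigma$. So the second equation has size and Lipschitz constant $o(1)$. If $w_2=\cC g_2$, then $\|g_2\|_\sigma\le2\sigma^{-2.12}\|w_2\|_X$, so Step 1 applies to the first equation. The system is therefore a contraction with constant $C\epsilon+o(1)$ on a ball of radius $C\epsilon$.

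The same bounds, applied to the linearized system, show that the new solution is nondegenerate. Multiplying the new amplitude by a factor in $[0,1]$ gives the path. The bound on $\phi/u^2$ persists by \eqref{eq:band}.

\textbf{Step 3: The new numbers.} By \eqref{eq:bandlim}, uniformly in $\zeta$,
\[
\sigma^{-2}w'(x_0+\sigma\zeta)=\epsilon\,\cC\big(b(n)h'(x+\lambda n)\big)+O(\epsilon^2)+o(1).
\]
These functions are holomorphic in a fixed strip around the real axis, so the expansion may be differentiated there. The new $Q(\cdot,0)$ is strictly convex for $|x-x_0|\le\sigma$, and the old one exceeds its minimum by $\sigma^2/4$ elsewhere. Hence the new minimum point is unique and equals $x_0+O(\epsilon\sigma)$. Finally, $\frac12(Q_{xx}-iQ_{xn})$ changes by $\partial_\zeta^2w'$, and the second derivative of $\cC(bh')$ at $0$ is $\int bJ$. This gives \eqref{eq:step} for small $\sigma$.
\end{proof}

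\begin{proof}[Proof of Proposition \ref{pro:model}]
The function $J$ is bounded and $O(n^{-2})$, uniformly in the range of Lemma \ref{lem:band}. It is the derivative of the Cauchy integral $\frac1{2\pi}\int h''(s)(\zeta-s)^{-1}ds$, evaluated at $\zeta=(\lambda-i)n$. This integral jumps by $-ih''(0)=-i(m^2-1)$ across the real axis at $0$. Therefore
\begin{equation}\label{eq:Jint}
\int_\R J\,dn=\frac{m^2-1}{1+\lambda^2}\,(1-i\lambda).
\end{equation}
If $m=\lambda=1$, then $h'=-\br s^{-3}$ has integral $-2$, and so
\begin{equation}\label{eq:Jfar}
J(n)\sim-\frac{2}{\pi(1-i)^3n^3}=\frac{1-i}{2\pi n^3}\qquad\text{as }n\to+\infty .
\end{equation}

Start from the state $a=0$, $w=0$, for which $K=\frac12$ and $\lambda=1$. Given a small $\eta>0$, choose $b$ so that $\int bJ$ equals \eqref{eq:Jint} up to a relative error $\eta$, whenever $K\le1-\eta$. For small $\epsilon$, each application of Lemma \ref{lem:band} then increases $K$ by an amount comparable to $\epsilon$, and changes $\lambda$ by at most $C\eta$ times that amount. After finitely many steps we reach a state with $1-\eta\le K<1$ and $|\lambda-1|\le C\eta$.

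By \eqref{eq:Jfar} there is another $b$ with $\re\int bJ>0$ at $K=\lambda=1$. With this $b$ and a fixed small $\epsilon$, one more step gives $K>1$, provided $\eta$ was small enough. Joining the paths gives (i).

For the last state choose $\beta(0)$ slightly larger than $-Q(x_0,0)$. As the difference tends to zero, $\partial_xu(x,0)$ takes values close to $-\sqrt K<-1$ just to the left of $x_0$. Also $\partial_xu\to-1/\sqrt2$ as $x\to-\infty$. This gives (iii).

If $w$ is a solution as in (ii), then \eqref{eq:phi} gives $\|g[w]-g[w_t]\|_{L^p}\le C\delta+4\mu_0\|\nabla(w-w_t)\|_{L^p}$. Thus $\|w-w_t\|_X\le C\delta$. Since the path is compact and nondegenerate, the inverse function theorem gives (ii) for small $\delta$.
\end{proof}

\section{Inviscid flows with a widening stream tube}\label{sec:inviscid}

The streamlines of $V_0$ are the curves $\theta-\rho^{-2}=\text{const}$, and $|V_0|^2=1+(\rho/2-1/\rho)^2$. Put $y_*=\sqrt2e^{i/2}$ and $e_*=V_0(y_*)$, a unit vector. For small $\ell>0$ we use the coordinate $y=y_*+\ell e_*\zeta$, in which
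\begin{equation}\label{eq:throat}
|V_0|^2=1+\tfrac12\ell^2(x+n)^2+O(\ell^3|\zeta|^3),\qquad\theta-\rho^{-2}=-\ell n+O(\ell^2|\zeta|^2).
\end{equation}
Along a streamline of $V_0$ from infinity to the radius $\sqrt2+s$, there is a constant $c_*>0$ such that
\begin{equation}\label{eq:cstar}
\exp\Big(-\int\big((|V_0|^2-1)^{-1/2}-|V_0|^{-1}\big)dl\Big)\sim c_*^{-1}(\sqrt2s)^{\sqrt2}\qquad\text{as }s\downarrow0 .
\end{equation}

Extend $(a_t,w_t)$ as constant for $t\ge1$. For $0\le t\le2$, $|\psi|\le\pi$ and a large integer $N$ define
\begin{align*}
A_t(\psi)&=c_*\ell^{3-\sqrt2}a_t(-\psi/\ell),\\
\Xi_t(\psi)&=H\big(N\sin^2(\tfrac\pi2A_t)-N\sin^2N\psi\big)+(t-1)_+H(2-N|\psi|),\\
\cB_t(\psi)&=-\tfrac12\big(1-\ell^2\beta(-\psi/\ell)\big)\,\Xi_t(\psi).
\end{align*}
The first term of $\Xi_t$ describes fine streaks which fill the fraction $A_t$ of the angles. The second is one more streak, which will carry the dipole. The function $\cB_t\le0$ is smooth on the circle and constant on $|\psi|\le1/N$, and $\cB_0=0$.

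Let $r_0>0$ be a small absolute constant. Suppose that $W+y/2$ is bounded and $W\cdot y<0$ for $\rho\ge r_0$. The \emph{label} $\psi(y)$ is the limit of $\theta$ along the backward streamline through $y$. We put
\[
e=W/|W|,\qquad q=\big(|W|^2-2\cB_t(\psi)\big)^{1/2},\qquad V=qe .
\]
Given also a point $z$, a number $\gamma$ and a field $v$, consider the conditions
\begin{equation}\label{eq:tube}
|z|,\ |\gamma-1|\le\epsilon\ell^2,\qquad |v|\le\epsilon\ \text{ for }\rho\le4r_0,\qquad\big|V-V_0-\ell^2e_*\overline{w_t(\zeta)}\big|\le\epsilon\delta\ell^2\ \text{ for }\rho\ge r_0 .
\end{equation}
Let $\epsilon=1$. By the last condition, streamlines stay within $O(\ell^2)$ of those of $V_0$ in bounded parts of $\{\rho\ge r_0\}$. By \eqref{eq:throat} and Proposition \ref{pro:model}, for small $\delta,\ell$ and large $N$ it follows that
\begin{equation}\label{eq:nostag}
|W|\ge c\ell,\qquad W\cdot y\le-c\ell\rho^2\qquad\text{for }\rho\ge r_0 .
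\end{equation}

\begin{definition}\label{def:inv}
An \emph{inviscid flow} at time $t$ is a field
\[
W=\gamma\,\frac{(y-z)^\perp}{|y-z|^2}-\frac y2+v,
\]
smooth on $\R^2\setminus\{z\}$, whose backward streamlines all tend to infinity, and such that:
\begin{itemize}
\item[(i)] $\Div W=-1$, $W\cdot\nabla W+\nabla P=0$ and $P+\frac12|W|^2=\cB_t(\psi)$ off $z$;
\item[(ii)] $v$ is continuous, $v(z)=z/2$, and $|\curl W|\le C|y-z|^{-5/2}$ near $z$;
\item[(iii)] at infinity $v\to0$, $\nabla v$ is bounded, and the circulation of $W$ tends to $2\pi$.
\end{itemize}
\end{definition}

\begin{proposition}\label{pro:inviscid}
If $\delta$ is small, $\ell$ is small and $N\ge N_0(\ell)$, then every inviscid flow which satisfies \eqref{eq:tube} with $\epsilon=1$ satisfies it with $\epsilon=\frac12$. Let $\rho_j=\sqrt2-\ell x_j/\sqrt2$. If $t=2$, then for some $c>0$, on all streamlines with $|\psi|\le1/N$,
\begin{equation}\label{eq:sign}
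|W|\Div e\ge c\ \text{ at }\rho=\rho_1,\qquad |W|\Div e\le-c\ \text{ at }\rho=\rho_2 .
\end{equation}
\end{proposition}

We need an estimate which does not see the number of streaks. Write $e=e^{i\vartheta}$, and let $\partial_e$, $\partial_\perp$ be the derivatives along $e$ and $ie$. Put $\kappa=\partial_e\vartheta$ and $\varpi=\partial_eP$. Condition (i) gives
\begin{equation}\label{eq:frame}
\partial_\perp P=-|W|^2\kappa,\qquad\varpi=-|W|\,\partial_e|W|,\qquad\Div e=\partial_\perp\vartheta=\frac{\varpi}{|W|^2}-\frac1{|W|} .
\end{equation}

\begin{lemma}\label{lem:tangential}
On a disc where $M^{-1}\le|W|\le M$ and $|P|+|\vartheta|\le M$, the functions $P,\vartheta,\varpi,\kappa$ satisfy interior H\"older estimates which depend only on $M$ and the disc.
\end{lemma}

\begin{proof}
Meyers' theorem \cite{Me} gives $s=s(M)>2$ such that
\[
\|\nabla F_1\|_{L^s}+\|\nabla F_2\|_{L^s}\le C\big\|\nabla F_1+|W|^2\nabla^\perp F_2\big\|_{L^s}
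\]
for compactly supported $F_1,F_2$. By \eqref{eq:frame}, $\nabla P+|W|^2\nabla^\perp\vartheta=W$. So $P$ and $\vartheta$ are locally bounded in $W^{1,s}$, and $F=(\varpi,\kappa)$ is locally bounded in $L^s$. Apply $\partial_e$ to \eqref{eq:frame}, using $[\partial_e,\partial_\perp]=-\kappa\partial_e-(\Div e)\partial_\perp$. This gives
\[
\big|\nabla\varpi+|W|^2\nabla^\perp\kappa\big|\le C(1+|F|^2).
\]
If $\chi$ is a cut-off on a disc of radius $r$, then
\[
\|\nabla(\chi F)\|_{L^s}\le C_r+C\|\chi F\|_{L^\infty}\le C_r+Cr^{1-2/s}\|\nabla(\chi F)\|_{L^s}.
\]
For small $r$ the last term is absorbed, and Morrey's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:inviscid}]
We argue by contradiction, along a sequence in which first $N\to\infty$ and then $\ell\to0$. We pass to subsequences freely, and in particular assume that $t$ converges. Put $r=|y-z|$.

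\textbf{Step 1: An equation for $V$.} Write $V=\gamma(y-z)^\perp/r^2-y/2+\tilde v$. We have $|V-W|\le Cr$ near $z$ and $|V-W|\le C/\rho$ near infinity. So $\tilde v(z)=z/2$, and $\tilde v$ vanishes at infinity. Since $P=-q^2/2$, formulas \eqref{eq:frame} give, in the variable $y$,
\begin{equation}\label{eq:dbar}
\overline{\tilde v}=\cC g,\qquad g=\Div V+1-i\curl V=1-\frac q{|W|}+\Big(1-\frac{q^2}{|W|^2}\Big)\partial_eq-i\,\frac{q^2-|W|^2}{q}\,\kappa .
\end{equation}
Here $g\in Y$, because $|g|\le C(1+r^2|\nabla W|)$ near $z$, where (ii) and elliptic estimates on dyadic annuli apply, and $g=O(\rho^{-2})$ at infinity. Using $|\nabla V|\le C(1+r^{-2})+|\nabla\tilde v|$ and $q\kappa=ie\cdot\partial_eV$, we obtain
\begin{equation}\label{eq:gfar}
\begin{aligned}
|g|&\le C|\cB_t|\big(\br y^{-2}+\min(r^2,\br y^{-2})|\nabla\tilde v|\big)&&\text{for }|y-y_*|\ge\tfrac1{10},\\
|\im g|&\le C|\cB_t|\,\rho^{-2}\big(\rho^{-2}+|\nabla\tilde v|\big)&&\text{for }\rho\ge2 .
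\end{aligned}
\end{equation}
The field $V-W$ is $O(\rho^{-2})$ times $W$, so it has no circulation at infinity. Hence
\begin{equation}\label{eq:zgamma}
\bar z=2(\cC g)(z),\qquad2\pi(\gamma-1)=\int\im g .
\end{equation}

\textbf{Step 2: The limit $N\to\infty$.} By \eqref{eq:tube}, \eqref{eq:nostag} and Lemma \ref{lem:tangential}, the functions $q,e,\partial_eq,\kappa$ converge locally uniformly off $z$. Near $z$ and near infinity, the gradient term in \eqref{eq:gfar} is absorbed by \eqref{eq:CZ}. Thus $g$ is bounded in $Y$, with uniformly small tails. So $\tilde v$ converges uniformly, and \eqref{eq:zgamma} passes to the limit.

Since $\Div W=-1$, the flux in a stream tube of angle $d\psi$ is $\mathsf f\,d\psi$, where $\mathsf f=\lim_{R\to\infty}\frac12R^2\exp(-\int dl/|W|)$ and the integral starts at the radius $R$. The area element is $\mathsf f|W|^{-1}d\psi\,dl$. Apart from labels of vanishing measure, $|W|=q_1:=(q^2-1+\ell^2\beta)^{1/2}$ on the fraction $A_t$ of the labels, and $|W|=q$ on the others. The streamlines converge. Therefore the indicator function of the slow fluid converges weakly to the function $\varphi$ given by
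\begin{equation}\label{eq:fraction}
\frac\varphi{1-\varphi}=\frac{A_t}{1-A_t}\,\frac q{q_1}\exp\Big(-\int\Big(\frac1{q_1}-\frac1q\Big)dl\Big),
\end{equation}
with integration along the streamline from infinity. The limit of $g$ is
\begin{equation}\label{eq:glim}
g=\varphi\Big[1-\frac q{q_1}+\Big(1-\frac{q^2}{q_1^2}\Big)\partial_eq-i\,\frac{q^2-q_1^2}{q}\,\kappa\Big].
\end{equation}
It satisfies \eqref{eq:gfar} with $\varphi$ in place of $|\cB_t|$.

\textbf{Step 3: Bounds uniform in $\ell$.} The support of $\varphi$ has labels $O(\ell)$. On it, $q_1^2=(\rho/2-1/\rho)^2+O(\ell^2\br y)$ for $\rho\ge r_0$, and $q_1\ge c\ell$. Near the throat, $dl=\sqrt2\,(1+O(|\rho-\sqrt2|+\ell^2))|d\rho|$. Also $q_1\le q$. Hence \eqref{eq:fraction} gives
\begin{equation}\label{eq:phibound}
\varphi\le C\ell^{3-\sqrt2}\ \text{ everywhere},\qquad\varphi\le C\ell^3\ \text{ for }\rho\le1,\qquad\varphi\le C\ell^2\br\zeta^{\sqrt2-1}\ \text{ for }|y-y_*|\le\tfrac1{10}.
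\end{equation}
In the last region $q_1$ is comparable to $\ell\br\zeta$.

Next split the integral in \eqref{eq:fraction} at $x=-R$. The upstream part differs from the one in \eqref{eq:cstar} by $O(R^{-2})+o(1)$ as $\ell\to0$. On the rest we use \eqref{eq:throat} and \eqref{eq:tube}. Letting $R\to\infty$ gives $\ell^{-2}\varphi\le(1+C\delta)\phi[w_t]+o(1)$ for bounded $\zeta$. With \eqref{eq:phibound} and Proposition \ref{pro:model}(i), we get $\varphi/q_1^2\le2\mu_0$ for $|y-y_*|\le\frac1{10}$. In this region $|\partial_eq|\le Cq_1+|\nabla\tilde v|$, so
\begin{equation}\label{eq:gnear}
|g|\le C\ell\br\zeta^{\sqrt2-2}+\min\big(10\mu_0,\,C\br\zeta^{\sqrt2-3}\big)|\nabla\tilde v|,\qquad|\im g|\le C\varphi(1+|\nabla\tilde v|).
\end{equation}
There $g$ is supported in a strip of width $O(\ell)$. For $\rho\ge1$ it is supported in a sector of angle $O(\ell)$ around a streamline. Combining \eqref{eq:gfar}, \eqref{eq:phibound}, \eqref{eq:gnear} and \eqref{eq:CZ}, we obtain
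\[
\|g\|_\ell\le C,\qquad\big\|g\mathbf 1_{\{|\zeta|\ge R\}}\big\|_\ell\le CR^{-c}+o(1).
\]
On bounded parts of $\{\rho\ge1\}$ the support of $g$ has measure $O(\ell)$, so its $L^1$ norm there is $O(\ell^{2+4/9})$. The regions $\rho\le1$ and $\rho\ge2$ are handled by \eqref{eq:gfar} and \eqref{eq:phibound}. Thus \eqref{eq:zgamma} gives $|z|+|\gamma-1|=o(\ell^2)$.

\textbf{Step 4: The limit $\ell\to0$.} As functions of $\zeta$, the $\ell^{-1}g$ converge weakly in $Y$ and have uniformly small tails. So $\ell^{-2}e_*\overline{\tilde v}$ converges uniformly to some $w\in X$, and $\|w-w_t\|_{L^\infty}\le\delta$. Locally in $\zeta$ we have $\ell^{-2}(q^2-1)\to Q$ and $\ell^{-1}q_1\to u$ uniformly, and $\ell^{-1}\partial_eq\to\frac12\partial_xQ$ weakly. The splitting used in Step 3 now gives $\ell^{-2}\varphi\to\phi[w]$. By \eqref{eq:glim}, $w$ solves \eqref{eq:model}, and so $w=w_t$.

This improves the first and last conditions in \eqref{eq:tube} by any prescribed factor. The middle one follows from $|v|\le|\tilde v|+|V-W|\le C\ell^2+Cr_0$, which holds for large $N$.

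Finally let $t=2$. Near the line $n=0$ the limit $g$ in \eqref{eq:glim} vanishes, so the convergence in $\ell$ holds there with all derivatives. On the last streak,
\[
|W|\Div e=-1-\frac{q\,\partial_eq}{|W|}\longrightarrow-1-\partial_xu ,
\]
where the convergence in $N$ was shown in Step 2. Proposition \ref{pro:model}(iii) gives \eqref{eq:sign}.
\end{proof}

From now on $\delta$, $\ell$ and $N$ are fixed, and constants may depend on them. Let $f_*$ be $-2\cB_2$ minus its mean. Then $\|f_*\|_{L^2}\le C\sqrt\ell<\varepsilon$ if $\ell$ was chosen small.

\section{Construction of the viscous solutions}\label{sec:viscous}

\subsection{Two lemmas}
Let $C_n$ be the space of continuous functions with $\|f\|_n=\sup\br y^n|f|<\infty$, and let $C_n^1$ and $C_n^{1,1/2}$ be the corresponding spaces with a derivative. Let $\mathcal N=\frac1{2\pi}\log|y|$ and $\cK=\nabla^\perp\mathcal N$. Put
\[
G=\frac1{4\pi}e^{-|x|^2/4},\qquad\cL=\Delta+\tfrac12x\cdot\nabla+1 .
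\]
For $b\in C^\infty(\mathbb S^1)$ with zero mean let $h_b=H(\rho-9)\,b(\theta)/\rho^2$. If $f'=-b$ and $f$ has zero mean, then $h_b-\curl(fy/\rho^2)$ is a compactly supported distribution of mass zero. Hence
\begin{equation}\label{eq:tail}
\cK*h_b=f(\theta)\,y/\rho^2+O(\rho^{-2}).
\end{equation}

\begin{lemma}\label{lem:linear}
For $n>3$, the operator $\cL$ has a bounded inverse from functions of zero integral in $C_n$ to functions of zero integral in $C_n^{1,1/2}$. Let $W=U-y/2$ with $U\in C_1$ divergence-free, and let $\chi\ge0$ be continuous, compactly supported and not zero. Then:
\begin{itemize}
\item[(i)] if $f\in W^{2,3}_{loc}$, $f_-\in C_3$ and $(\chi-\cL_W)f\ge0$, then $f\ge0$;
\item[(ii)] for $g\in C_4$ there is a unique $f=S(W,\chi;b,g)$ with $(\chi-\cL_W)f=g$ and $f-h_b\in C^1_3$. One has $\int\chi f=\int g$. The function $f-h_b\in C_4^{1,1/2}$ depends continuously on $(U,\chi)\in C_1\times C_1$, and boundedly on $(b,g)\in C^2\times C_4$;
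\item[(iii)] if $b=0$ and $2,\nu^{-1},\|U\|_1,\|\chi\|_1\le M$, then $\|f\|_{C_3^1}\le M^C(\|g\|_4+\|f\|_{L^1(\rho\le M^C)})$.
\end{itemize}
\end{lemma}

\begin{lemma}[Vortex cores]\label{lem:core}
There are absolute constants $\delta_0,\delta_1>0$ and a radial function $0\le\chi\in C_c^\infty$ with the following properties. Let $\tilde G\in C_5^1$ satisfy $\int\tilde G=1$ and $\|\tilde G-G\|_5\le\delta_0$. Put $\Psi=\mathcal N*\tilde G+\varphi$ and $\Theta=e^{4\pi\Psi}$.
\begin{itemize}
\item[(i)] Wherever $|\varphi|+\br x|\nabla\varphi|+|\Delta\varphi|\le\delta_1$, the function $\Theta$ is comparable to $\br x^2$, and
\begin{gather*}
|\nabla\Theta|^2\le C\Theta,\qquad|\Delta\Theta|\le C+\tfrac1{100}\Theta,\qquad\tfrac12x\cdot\nabla\Theta\ge\tfrac{99}{100}\Theta-C,\\
(\chi-\cL)\Theta^{-5/4}\ge\tfrac1{10}\Theta^{-5/4},\qquad(\Delta-\tfrac12x\cdot\nabla-\chi)\Theta\le-1 .
\end{gather*}
\item[(ii)] Consider a sequence of solutions of
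\[
\cL\tilde G=\Gamma\,\nabla^\perp\Psi\cdot\nabla\tilde G-f,\qquad\Gamma\in\R .
\]
Assume that each $\varphi$ has compact support and obeys the bound in (i), that $|\nabla\varphi|+|\Delta\varphi|\to0$ uniformly, and that $|f|\le o(1)\chi$. Then eventually $0\le\tilde G\le Ce^{-c|x|^2}$ and $|\nabla\tilde G|\le C(1+|\Gamma|)e^{-c|x|^2}$. If also $\Gamma\int\tilde G\nabla\varphi\to0$, then $\|\tilde G-G\|_5\to0$.
\end{itemize}
\end{lemma}

Both lemmas are proved in Appendix \ref{sec:app}. The constant $r_0$ of Section \ref{sec:inviscid} is taken much smaller than $\delta_1$.

\subsection{The fixed point problem}
Choose $k$ disjoint closed intervals $I_i=[\psi_i-\sigma_*,\psi_i+\sigma_*]$ in $(-1/N,1/N)$. We shall choose, in this order, small numbers $r_*$, $d$, $r_c$ and $\nu$. The parameter $t$ now runs over $[0,3]$, with $\cB_t=\cB_2$ for $t\ge2$.

We construct $k$ flows at once. They share one unknown $c$, a trigonometric polynomial of degree at most $1/\nu$ with zero mean. The $i$-th flow, whose index we omit, has the further unknowns
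\[
G_0,G_1,G_2\in C_5^1\ \text{ with }\int G_j=1,\qquad\tilde\omega,\tilde\eta\in C_3^1,\qquad z_0\in\mathbb C,\qquad\gamma_0,\varrho\in\R,\qquad\mathbf p\in\R^3 .
\]
Its vorticity is
\[
\Omega=\Omega_0+\Omega_1+\Omega_2+\omega+\eta,\qquad\Omega_j=\frac{2\pi\gamma_j}\nu G_j\Big(\frac{y-z_j}{\sqrt\nu}\Big),\qquad\omega=h_{2\cB_t'}+\tilde\omega,\qquad\eta=h_c+\tilde\eta .
\]
Here $\Omega_0$ is the central vortex, $\Omega_1+\Omega_2$ is the dipole, $\omega$ carries the streaks, and $\eta$ is a remainder. The main flow is
\[
W^m=\cK*\Omega_0-\frac y2+v,\qquad v=\cK*(\omega+\eta).
\]
Let $z_1$ be the point of radius $\varrho$ on the streamline of $W^m$ with label $\psi_i$, and write $W^m(z_1)=q_*e_1$ with $q_*>0$ and $|e_1|=1$. Put
\[
e'=e_1e^{ip_3},\qquad z_2=z_1+ide',\qquad\gamma_1=dq_*(1+p_1),\qquad\gamma_2=-dq_*(1+p_2).
\]
The full flow, and the flow with the dipole smoothed out, are
\[
W=\cK*\Omega-\frac y2,\qquad\tilde W=W^m+\nabla^\perp\Big(H\Big(\frac{|y-z_1|}{r_*}-1\Big)\,\mathcal N*(\Omega_1+\Omega_2)\Big).
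\]

Let $\mathcal O$ be the set of $t$ and unknowns for which $W^m\cdot y<0$ on $\{\rho\ge r_0\}$, the quadruple $(W^m,z_0,\gamma_0,v)$ satisfies \eqref{eq:tube} with some $\epsilon<1$, and
\begin{equation}\label{eq:O}
\begin{gathered}
\|G_j-G\|_5<\delta_0,\quad\|\nabla G_j\|_5<\nu^{-2},\quad\|\omega\|_{L^\infty}<\nu^{-1/2},\quad\|\tilde\omega\|_{C_3^1}<e^{1/\sqrt\nu},\\
\|\tilde\eta\|_{C_3^1}+\|c\|_{C^2}<e^{-1/\sqrt\nu},\qquad|\mathbf p|<\sqrt d,\qquad\rho_1<\varrho<\rho_2,
\end{gathered}
\end{equation}
for all $k$ flows. This set is bounded and relatively open. By \eqref{eq:nostag}, labels are defined on its closure. There $|\gamma_1+\gamma_2|\le Cd^{3/2}$, so $|\tilde W-W^m|+|\curl(\tilde W-W^m)|\le Cd$ for small $\nu$.

The field acting on the $j$-th core, and its average, are
\[
F_j=W-\cK*\Omega_j+\tfrac12(y-z_j),\qquad\br{F_j}=\frac1{2\pi\gamma_j}\int F_j\Omega_j .
\]
Write $F_j-\br{F_j}=\nabla^\perp\Phi_j$ with $\Phi_j(z_j)=0$, and let $F_j^c=\nabla^\perp\big(H(2-|y-z_j|/r_c)\Phi_j\big)$. Put $\chi_j=\chi((y-z_j)/\sqrt\nu)$ and $\chi_*=\sum\chi_j$. Let $\eta_0=\omega+\eta$ and $\eta_1=\eta_2=\eta$. Define
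\begin{gather*}
\mu_j=\frac{\int\chi_j\eta_j}{\int\chi_j},\qquad f_j=\frac{\nu\,\chi_j(\eta_j-\mu_j)}{2\pi\gamma_j},\\
\mathcal E=\sum_j\big(F_j-\br{F_j}-F_j^c\big)\cdot\nabla\Omega_j+(W-\tilde W)\cdot\nabla\omega .
\end{gather*}
The term $\mathcal E$ is the leak. To compensate it, let $\mathsf l\in\R^{2k}$ be the list of the numbers $\int\chi_jS(W,\chi_*;0,-\mathcal E)$, for $j=1,2$ and all $k$ flows. Let $\cT c'\in\R^{2k}$ be the same list for $S(W,\chi_*;c',0)$, where $c'$ ranges over the space of $c$ with the $L^2$ product.

We define new values of the unknowns as follows. In the first line, $F^c_j$ and $f_j$ are evaluated at $z_j+\sqrt\nu x$.
\begin{align*}
\hat G_j&=G+\cL^{-1}\Big[\Big(\frac{2\pi\gamma_j}\nu\cK*G_j+\nu^{-1/2}F_j^c\Big)\cdot\nabla G_j-f_j\Big],\\
\hat\omega&=S(\tilde W,\chi_0;2\cB_t',0),\qquad\hat c=-\cT^*\max(\cT\cT^*,\nu)^{-1}\mathsf l,\qquad\hat\eta=S(W,\chi_*;\hat c,-\mathcal E),\\
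\hat z_0&=z_0+2\br{F_0},\qquad\hat\gamma_0=1-\gamma_1-\gamma_2-\frac1{2\pi}\int(\tilde\omega+\tilde\eta),\\
\hat{\mathbf p}&=\mathbf p+q_*^{-1}\big(\re\br{F_2}\overline{e'},\ \re\br{F_1}\overline{e'},\ \im\br{F_1}\overline{e'}\big),\\
\hat\varrho&=(1-\varsigma)\tfrac12(\rho_1+\rho_2)+\varsigma\big(\varrho+\im\br{F_2}\overline{e'}\big),\qquad\varsigma=(t-2)_+ .
\end{align*}
Subtract $G$, $1$ and $\frac12(\rho_1+\rho_2)$ from $G_j$, $\gamma_0$ and $\varrho$. We then have a map $\mathbf x\mapsto T(t,\mathbf x)$ in a Banach space, defined on $\overline{\mathcal O}$, and $(0,0)\in\mathcal O$.

For fixed $\nu$, this map is continuous and compact. Indeed, the argument of $\cL^{-1}$ is bounded in $C_6$ and has zero integral, and $C_6^{1,1/2}$ embeds compactly in $C_5^1$. The functions $\tilde\omega$, $\tilde\eta$, $\Omega_j$ range over a compact subset of $C_{5/2}$, so $W+y/2$ and $\tilde W+y/2$ range over a compact subset of $C_1$. By Lemma \ref{lem:linear}(ii), the new $\tilde\omega$ and $\tilde\eta$ are bounded in $C_4^{1,1/2}$, which embeds compactly in $C_3^1$.

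\begin{proposition}[A priori estimates]\label{pro:apriori}
The numbers $r_*,d,r_c$ can be chosen so that the following holds for all small $\nu$. Let $(t,\mathbf x)\in\overline{\mathcal O}$ and $\mathbf x=\tau T(t,\mathbf x)$, where $0\le\tau\le1$ and either $t=0$ or $\tau=1$. Then $(t,\mathbf x)\in\mathcal O$. Moreover, $\cT\cT^*\ge\nu$ and $\|c\|_{C^2}\le e^{-c_1/\nu}$ for some $c_1>0$, and the $k$ vorticities are distinct.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{pro:apriori} and the homotopy invariance of the Leray-Schauder degree, first in $\tau$ and then in $t$, the map $T(3,\cdot)$ has a fixed point. At this point all $\br{F_j}$ vanish, and
\begin{gather*}
\cL_W\Omega_j=-\chi_j(\eta_j-\mu_j)-(F_j-F_j^c)\cdot\nabla\Omega_j,\\
\cL_W\omega=\chi_0\omega-(W-\tilde W)\cdot\nabla\omega,\qquad\cL_W\eta=\chi_*\eta+\mathcal E .
\end{gather*}
The sum is $\cL_W\Omega=\sum\mu_j\chi_j$. Since $\cT\cT^*\ge\nu$, we have $\cT c=-\mathsf l$, that is, $\mu_1=\mu_2=0$. Lemma \ref{lem:linear}(ii) gives $\int\chi_0\omega=0$ and $\int\chi_*\eta=-\int\mathcal E=0$, so $\mu_0=0$ too. Thus each of the $k$ vorticities solves \eqref{eq:vort}, and is smooth by elliptic regularity.

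The difference $\Omega-h_{2\cB_2'+c}$ lies in $C_4$ and has integral $2\pi$. Let $f$ have zero mean and $f'=-2\cB_2'-c$. This function is the same for all $k$ flows, and \eqref{eq:tail} gives
\[
\cK*\Omega=\frac{y^\perp+f(\theta)y}{\rho^2}+O(\rho^{-2}),\qquad\|f-f_*\|_{C^2}\le Ce^{-c_1/\nu}.
\]
Undoing the rescaling with $\alpha=1/\nu$ gives $k$ distinct solutions of \eqref{eq:Leray} with the datum \eqref{eq:datum}. Since $e^\Delta u_0-u_0=O(\rho^{-3})$ and all the vorticities lie in $L^2$, they satisfy \eqref{eq:decay}.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

This section proves Proposition \ref{pro:apriori}. Throughout, $(t,\mathbf x)$ is as in that proposition, and $\nu$ is small depending on $d$ and $r_c$. If $\tau<1$, then $t=0$ and so $\omega=0$.

\subsection{The cores}
On the disc $|y-z_j|\le\min(d/2,r_0)$ we have $|F_j|\le C$ and $|\curl F_j|\le C\nu^{-1/2}$. On the whole plane $|F_j|\le C\nu^{-1/2}$. Hence $|\br{F_j}|\le C$. The function $G_j$ solves the equation in Lemma \ref{lem:core}(ii), with
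\[
\Gamma=\frac{2\pi\tau\gamma_j}\nu,\qquad f=\tau f_j,\qquad\varphi(x)=\frac1{2\pi\gamma_j}\big(H(2-|y-z_j|/r_c)\Phi_j\big)\Big|_{y=z_j+\sqrt\nu x}.
\]
We have $|\varphi|+\br x|\nabla\varphi|\le Cr_c/|\gamma_j|$, which is at most $\delta_1/2$ if $r_c$ is a small multiple of $d$. Also $|\nabla\varphi|+|\Delta\varphi|\to0$, and $|f|\le o(1)\chi$. So $G_j$ has a Gaussian tail. The field $F_j^c$ agrees with $F_j-\br{F_j}$ for $|y-z_j|\le r_c$, and the latter has average zero. Hence $\Gamma\int G_j\nabla\varphi\to0$. We conclude that
\begin{equation}\label{eq:cores}
\|G_j-G\|_5\to0,\qquad G_j+\nu|\nabla G_j|\le Ce^{-c|x|^2}.
\end{equation}

\subsection{The streaks}
In this subsection $r=|y-z_0|$, and the constants do not depend on $d$. The streaks wind around the central vortex, and their vorticity is not uniformly integrable there. We control it through its Bernoulli function.

\begin{lemma}\label{lem:streaks}
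One has $|\tilde\omega|\le Cr^{-5/2}$, $\|\omega\|_{L^\infty}\le C\nu^{-0.475}$ and $\|\tilde\omega\|_{C_3^1}\le\nu^{-C}$. The fields $v$ are bounded, equicontinuous and $O(\rho^{-1/2})$, uniformly in $\nu$.
\end{lemma}

\begin{proof}
\textbf{Step 1: A global barrier.} For $r\le3r_0$ write $\tilde W=2\pi\gamma_0\nabla^\perp\Psi-\frac12(y-z_0)$. By \eqref{eq:tube} and \eqref{eq:O}, Lemma \ref{lem:core}(i) applies to $\Psi$ in the variable $(y-z_0)/\sqrt\nu$. Let $\Theta_0$ be the resulting function, which is annihilated by $\nabla^\perp\Psi\cdot\nabla$. Put
\[
\log\Theta=H(3-r/r_0)\log(\nu\Theta_0)+\Lambda(r).
\]
Here $\Lambda$ is nondecreasing, vanishes for $r\le\frac32r_0$, has a large derivative from $2r_0$ up to a large radius, and has $\Lambda'\ge2/r$ from there on, with equality near infinity. By \eqref{eq:nostag}, we can choose it so that $\tilde W\cdot\nabla\log\Theta\le-0.9$ for $r\ge r_0$. Then $\Theta$ is comparable to $r^2+\nu$, and
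\[
(\chi_0-\cL_{\tilde W})\Theta^{-5/4}\ge\tfrac1{10}\Theta^{-5/4}\quad\text{on }\R^2 .
\]
Since $\cL_{\tilde W}h_{2\cB_t'}=O(\br y^{-3})$, Lemma \ref{lem:linear}(i) gives $|\tilde\omega|\le C\Theta^{-5/4}$. It follows that $\|\tilde W+y/2\|_1\le\nu^{-C}$, and Lemma \ref{lem:linear}(iii) bounds $\|\tilde\omega\|_{C_3^1}$.

\textbf{Step 2: The Bernoulli function.} Consider the annulus $\nu^{0.495}\le r\le r_0$. There $|\tilde W|\ge1/(2r)$, and $|\curl\tilde W|\le C\nu^{-1/2}$ by \eqref{eq:cores} and \eqref{eq:O}. Since $\int\chi_0\omega=0$, there is a single-valued function $B$ with
\[
\nabla^\perp B=\omega\tilde W-\nu\nabla\omega .
\]
By interior gradient estimates, we can normalize it so that $|B|\le C$ on $r=r_0$ and $|B|\le\nu^{-C}$ in the annulus. Let $\mathcal M=\tilde W\cdot\nabla-\nu\Delta$. Then
\[
\mathcal M\omega=\omega,\qquad\mathcal MB=-\nu\,\omega\curl\tilde W,\qquad|\nabla B|^2\ge\tfrac12|\tilde W|^2\omega^2-\nu^2|\nabla\omega|^2 .
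\]
Hence $Z=1+B^2+\nu^{0.9}\omega^2$ satisfies
\[
\mathcal MZ\le\big(2\nu^{0.9}-\tfrac12\nu|\tilde W|^2\big)\omega^2+2\nu\frac{(\curl\tilde W)^2}{|\tilde W|^2}B^2\le Cr^2Z .
\]
Indeed, the first term is positive only for $r\ge\nu^{0.05}/4$, where Step 1 bounds it by $r^2$.

By Lemma \ref{lem:core}(i), for large fixed $M$ both $e^{-M\Theta}$ and $\Theta^{-M}$ are strict supersolutions of $\mathcal M-Cr^2$ in the annulus. The maximum principle gives $Z\le C_M+C_M\nu^{-C}(\nu^{0.495}/r)^{2M}$. Taking $M$ large, we get
\[
|B|\le C,\qquad|\omega|\le C\nu^{-0.45}\qquad\text{for }\nu^{0.49}\le r\le r_0 .
\]
In the disc $r\le\nu^{0.49}$, comparison with $\Theta^{-5/4}$ gives $|\omega|\le C\nu^{-0.475}$.

\textbf{Step 3: The velocity.} In complex notation, $E=B-i\nu\omega$ is bounded for $r\ge\nu^{0.49}$ and satisfies $2\partial_{\bar y}E=-i\omega\tilde W$. Let $\chi_\nu=H(r\nu^{-0.49}-1)$. For $r<r_0$,
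\[
2\partial_{\bar y}\big(\overline{\cK*\omega}-\chi_\nu E/\tilde W\big)=-i(1-\chi_\nu)\omega-2E\,\partial_{\bar y}(\chi_\nu/\tilde W).
\]
The right side is bounded in $L^{2.02}(r\le r_0/2)$. For the first term this follows from Step 2. The second is $O(1+r^2|\nabla\tilde W|)$, and we use $|\curl\tilde W|\le Cr^{-5/2}$ with elliptic estimates on dyadic annuli. Since $v$ is bounded there and $|\chi_\nu E/\tilde W|\le Cr$, we obtain $|v(y)-v(z_0)|\le Cr^c+o(1)$, where $o(1)$ is the exponentially small contribution of $\eta$. Away from $z_0$, equicontinuity and decay follow from Step 1 and Cauchy's formula outside the circle $r=r_0$.
\end{proof}

\begin{lemma}\label{lem:limit}
As $d\to0$, with $\nu$ small depending on $d$, every sequence $(W^m,z_0,\gamma_0,v)$ has a subsequence converging to an inviscid flow $W^E$ which satisfies \eqref{eq:tube} with $\epsilon=1$. The convergence of $v$, and that of $W^m$ and $V$ on $\{\rho\ge r_0\}$, is uniform. The label of $W^E$ satisfies $|\nabla^j\psi|\le C\rho^{-j}$ for $\rho\ge r_0$ and $j=1,2$, with $C$ independent of the sequence.
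\end{lemma}

\begin{proof}
Compactness follows from \eqref{eq:cores} and Lemma \ref{lem:streaks}. If $t=0$, the equations for $z_0$ and $\gamma_0$ show that the limit is $V_0$. Otherwise $\tau=1$. Then $\br{F_0}=0$ gives $v(z)=z/2$, and the equation for $\gamma_0$ gives the circulation at infinity. Off $z$, the limit vorticity solves $\Div(\omega W^E)=0$, and $\omega=2\cB_t'/\rho^2+O(\rho^{-5/2})$. So $\omega W^E=\nabla^\perp B$, where $B$ is constant on streamlines and can be normalized to tend to $\cB_t(\theta)$ at infinity. The limit of $\Theta$ shows that backward streamlines tend to infinity. This is condition (i) of Definition \ref{def:inv}.

The vorticity is locally bounded off $z$. So the limit is log-Lipschitz, its streamlines are unique, and the labels converge uniformly. In the variables $(\log\rho,\theta)$, the streamlines solve an ordinary differential equation whose right side is integrable at infinity. The function $\rho^2\omega$ is transported along them from the smooth values $2\cB_t'$, up to a factor with an integrable logarithmic derivative. It is therefore H\"older continuous, uniformly on dyadic annuli. Alternating Schauder estimates with this transport formula gives smoothness and the bounds for $\psi$.
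\end{proof}

By Lemma \ref{lem:limit} and Proposition \ref{pro:inviscid}, the conditions \eqref{eq:tube} hold with $\epsilon=\frac34$ once $d$ is small. We fix $r_*$ so that, for all the limits $W^E$, one has $|\psi-\psi_i|\le\sigma_*/2$ and $\rho\ge1$ on the disc $D=\{|y-z_1|\le3r_*\}$. Each flow has its dipole on the label $\psi_i$ of its own limit. Two flows with the same vorticity would have the same limit and the same dipole, so the $k$ vorticities are distinct.

\begin{lemma}\label{lem:leak}
For small $d$, we have $|\omega|\le e^{-c/\nu}$ on $D$ and $\|\mathcal E\|_4\le e^{-c/\nu}$, where $c>0$ may depend on $d$ and $r_c$.
\end{lemma}

\begin{proof}
Let $\psi$ be the label of an inviscid flow $W^E$ close to $W^m$, and put
\[
\phi=\epsilon_1\Big((\psi-\psi_i)^2-\sigma_*^2\Big(1-\frac1{2\rho}\Big)\Big).
\]
On $\{\phi<0\}$ we have $\rho>\frac12$. Since $\tilde W$ is uniformly close to $W^E$, we also have $\tilde W\cdot\nabla\phi\ge c\epsilon_1/\rho\ge2|\nabla\phi|^2$ there, if $\epsilon_1$ is small. Hence $\Theta^{-5/4}e^{\phi/\nu}$ is a strict supersolution on this set. The function $\cB_t'$ vanishes near $I_i$, so on this set $|\omega|\le C\Theta^{-5/4}$ and $\omega=O(\rho^{-3})$. The maximum principle gives $|\omega|\le C\Theta^{-5/4}e^{\phi/\nu}$. On $D$ we have $\phi\le-\epsilon_1\sigma_*^2/4$.

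Interior gradient estimates now bound the last term of $\mathcal E$. The other terms are supported in $|y-z_j|\ge r_c$, where \eqref{eq:cores} applies.
\end{proof}

\subsection{The dipole}
Fix a small $d$, and let $\nu\to0$ along a sequence. By Lemma \ref{lem:streaks}, we may assume that all parameters converge, and that $W^m$ and $W$ converge locally uniformly off the vortices. We use the same letters for the limits. By Lemma \ref{lem:leak}, the limit $W^m+y/2$ is harmonic in $D$. So on a smaller disc $W^m$ is close in $C^2$ to an inviscid flow. In the limit,
\[
\br{F_1}=q_*\big(e_1-(1+p_2)e'\big),\qquad\br{F_2}=W^m(z_2)-q_*(1+p_1)e' .
\]
It follows that $|\hat{\mathbf p}|\le Cd$, so $|\mathbf p|<\sqrt d$.

If $t\le2$, then $\varrho=\frac12(\rho_1+\rho_2)$. If $t>2$, then $\br{F_1}=0$, so $p_3=0$ in the limit, and
\[
\im\br{F_2}\overline{e'}=d\,\Big(|W^m|\Div\frac{W^m}{|W^m|}\Big)(z_1)+O(d^2).
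\]
By \eqref{eq:sign}, this is positive for $\varrho=\rho_1$ and negative for $\varrho=\rho_2$. In both cases $\hat\varrho\ne\varrho$. Hence $\rho_1<\varrho<\rho_2$ for small $\nu$.

We also need the phase portrait of the limit field $W$. Let $\mathcal A_j$ be the set of points whose forward orbit tends to $z_j$.

\begin{lemma}\label{lem:basins}
The sets $\mathcal A_j$ are open, and their union is dense. For $j=1,2$, the set $\mathcal A_j$ contains a sector $\{\theta\in I_{ij},\ \rho\ge R\}$, where $I_{ij}\subset I_i$ is an arc. For every closed arc $I$ disjoint from $I_i$, the set $\mathcal A_0$ contains a sector $\{\theta\in I,\ \rho\ge R\}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:core}(i) on $|y-z_j|\le r_c$, with the stream function of $W+\frac12(y-z_j)$, and call the result $\Theta_j$. The limit of $\nu\Theta_j$ is a strict Lyapunov function. So each $z_j$ attracts a neighbourhood, and $\mathcal A_j$ is open.

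In the variable $\xi=(y-z_1)/(de')$, the field $\overline We'/q_*$ tends to $1-1/(\xi(\xi-i))$ as $d\to0$, and this function has two simple zeros. For large $|\xi|$, the field $W$ is close to $W^m$, which has no zeros off $z_0$. So $W$ has exactly two zeros, both hyperbolic saddles. Forward orbits are bounded. There is no closed curve made of orbits, because the flux through it would be both zero and minus the enclosed area. By the Poincar\'e-Bendixson theorem, every orbit tends to a vortex or a saddle. The stable sets of the saddles have measure zero, which gives the density.

Outside the disc $|y-z_1|\le2r_*$, the field $W$ is uniformly close to $W^E$. So an orbit which comes from a direction outside $I_i$ misses this disc, enters $\{\rho\le\frac12\}$, and tends to $z_0$.

Finally, $\mathcal A_j$ is invariant and the flow contracts area, so $\mathcal A_j$ has infinite area. It therefore contains an arc of a large circle, and the region swept out by this arc in backward time. If this region has angular width $\vartheta(\rho)$, the inward flux $\mathsf f$ through it satisfies $\mathsf f'=\rho\vartheta$ and $\mathsf f=\frac12\rho^2\vartheta(1+O(1/\rho))$. Hence $\vartheta$ has a positive limit, and the region contains a sector.
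\end{proof}

\subsection{The remainder}

\begin{lemma}\label{lem:exchange}
As $\nu\to0$, $\|S(W,\chi_*;0,g)\|_{C_3^1}\le e^{o(1/\nu)}\|g\|_4$. Moreover, $\cT\cT^*\ge\nu$ for small $\nu$.
\end{lemma}

\begin{proof}
It suffices to argue along a sequence as in the previous subsection. Let $X_s$ solve $dX=W(X)ds+\sqrt{2\nu}\,d\mathsf B$, where $\mathsf B$ is a Brownian motion. Kill it at the rate $\chi_*(X_s)$, and call the killing time $T_*$.

\textbf{Step 1: The time before killing.} By Lemma \ref{lem:core}(i), $(\nu\Delta+W\cdot\nabla-\chi_j)\Theta_j\le-1$ for $|y-z_j|\le r_c$. By Dynkin's formula, a path starting within $r_1$ of $z_j$ is killed in the $j$-th core before the time $\nu^{-2}$ with probability at least
\begin{equation}\label{eq:kill}
1-C(r_1/r_c)^2-o(1).
\end{equation}
Fix $r_1$ so that this exceeds $\frac12$, and fix $R_0$ so that $W\cdot y\le-\rho^2/4$ for $\rho\ge R_0$.

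Let $\epsilon>0$. Since $\bigcup\mathcal A_j$ is dense, there is $T_\epsilon$ with the following property. Every point of $\{\rho\le R_0\}$ at distance more than $r_1$ from the vortices can be steered to within $r_1/2$ of a vortex, in time at most $T_\epsilon$, by adding to the limit field a control $\mathsf u(s)$ with $\int|\mathsf u|^2\le\epsilon$. Indeed, it suffices to move in unit time onto one of finitely many nearby orbits in $\bigcup\mathcal A_j$. The limit field is log-Lipschitz off the vortices, so the controlled diffusion follows this path with probability tending to one. The Girsanov density has second moment at most $e^{\epsilon/2\nu}$. By the Cauchy-Schwarz inequality and \eqref{eq:kill},
\[
\mathbb P_y(T_*\le T_\epsilon+\nu^{-2})\ge\tfrac18e^{-\epsilon/2\nu}\qquad\text{for }\rho\le R_0 .
\]
For $\rho\ge R_0$ we have $(\nu\Delta+W\cdot\nabla)\rho^{-1}\ge\frac14\rho^{-1}$. So for $R\ge R_0$, the entrance time $T_R$ of $\{\rho\le R\}$ is finite and
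\begin{equation}\label{eq:outer}
\mathbb E_y\int_0^{T_R}|X_s|^{-1}ds\le4/R .
\end{equation}
By the strong Markov property, the expected time spent in $\{\rho\le\nu^{-C}\}$ before $T_*$ is $e^{o(1/\nu)}$, uniformly in $y$.

If $\varphi$ is continuous with compact support, the function $\mathbb E_y\int_0^{T_*}\varphi(X_s)ds$ is therefore a bounded solution of the adjoint equation. Integration by parts gives, for $f=S(W,\chi_*;0,g)$,
\begin{equation}\label{eq:dual}
\int\varphi f=\int g(y)\,\mathbb E_y\Big[\int_0^{T_*}\varphi(X_s)ds\Big]dy .
\end{equation}
Thus $\|f\|_{L^1(\rho\le\nu^{-C})}\le e^{o(1/\nu)}\|g\|_{L^1}$, and Lemma \ref{lem:linear}(iii) gives the first claim.

\textbf{Step 2: The fluxes.} Let $P_j(y)$ be the probability of being killed in the $j$-th core, so that $\sum P_j=1$. The diffusion follows the limit orbits on finite time intervals. By \eqref{eq:kill}, with $r_1$ arbitrarily small, $P_j\to1$ locally uniformly on $\mathcal A_j$.

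Suppose that $\mathcal A_j$ contains a sector over an open arc $I$, and let $\varphi\in C_c^\infty(I)$ with $0\le\varphi\le1$. We have $(\nu\Delta+W\cdot\nabla)\varphi(\theta)=O(1/\rho)$. Stopping at $T_R$ and using \eqref{eq:outer}, we get for large $R$
\begin{equation}\label{eq:sector}
P_j\ge\varphi(\theta)-C/R-o(1)\qquad\text{for }\rho\ge R .
\end{equation}
For a smooth $c'$ with zero mean put $h=H(\rho/R-1)c'(\theta)/\rho^2$. Then $S(W,\chi_*;c',0)=h+S(W,\chi_*;0,\cL_Wh)$, and \eqref{eq:dual} gives
\begin{equation}\label{eq:flux}
\int\chi_jS(W,\chi_*;c',0)=\int P_j\,\cL_Wh=\iint P_j\,c'(\theta)\frac{H'(\rho/R-1)}{2R}\,d\rho\,d\theta+O\Big(\frac{\|c'\|_{C^2}}R\Big).
\end{equation}
Choose $c'_{ij}$ to be a bump of integral $2$ inside $I_{ij}$, minus such a bump outside all the intervals $I_1,\dots,I_k$. Let $\nu\to0$ and then $R\to\infty$. By Lemma \ref{lem:basins} and \eqref{eq:sector}, the $2k\times2k$ matrix of fluxes of the $c_{ij}'$ tends to the identity. By \eqref{eq:flux}, the same is true for their Fourier truncations of degree $1/\nu$. Hence $\cT\cT^*$ is bounded below along the sequence.
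\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:apriori}]
Lemmas \ref{lem:leak} and \ref{lem:exchange} give $|\mathsf l|\le e^{-c/2\nu}$. The norms on the space of $c$ are equivalent up to powers of $\nu$. Hence $\|c\|_{C^2}+\|\tilde\eta\|_{C_3^1}\le e^{-c_1/\nu}$. The other inequalities in \eqref{eq:O} are strict by \eqref{eq:cores}, Lemma \ref{lem:streaks} and the estimates for $\mathbf p$ and $\varrho$. The conditions \eqref{eq:tube} with $\epsilon=\frac34$, and the distinctness of the flows, were obtained after Lemma \ref{lem:limit}.
\end{proof}

\appendix
\section{Technical proofs}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
By scaling we may take $\nu=1$, at the cost of powers of $\nu$. The semigroup of $\cL$ is
\[
e^{s\cL}f(x)=\frac1{4\pi a}\int e^{-|x-e^{-s/2}x'|^2/4a}f(x')\,dx',\qquad a=1-e^{-s}.
\]
If $\int f=0$ and $n>3$, then $\|\nabla^je^{s\cL}f\|_n\le Ca^{-j/2}e^{-s/2}\|f\|_n$. For $s\le1$ this is the usual estimate for the heat kernel. For $s\ge1$, subtract the value of the kernel at $x'=0$, and treat separately the regions where $e^{-s/2}|x'|$ is smaller or larger than $\br x/2$. Thus $\cL^{-1}=-\int_0^\infty e^{s\cL}ds$ has the stated property.

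For (i), Kato's inequality gives $(\chi-\cL_W)f_-\le0$. Testing with expanding cut-offs shows that this distribution has total mass $\int\chi f_-\ge0$. So it vanishes, and $\chi f_-=0$. The strong maximum principle gives $f_-=0$.

For (ii) we may take $b=0$, since $\cL_Wh_b\in C_4$. Let $\Pi f=(\int f)G$. The operator $\cL+\Pi$ has the inverse $\mathcal Q=\cL^{-1}(I-\Pi)+\Pi$, which maps $C_4$ to $C_4^{1,1/2}$. The equation reads
\[
f=\mathcal Q(\Pi f+\chi f+U\cdot\nabla f-g).
\]
This is a compact perturbation of the identity in $C_3^1$. It is injective by (i), hence invertible, with continuous dependence on the coefficients. Integration of the equation gives $\int\chi f=\int g$, since $b$ has zero mean.

The same formula gives $\|f\|_{C_4^{1,1/2}}\le C\|g\|_4+CM\|f\|_{C_3^1}$. Now (iii) follows from the interpolation inequality $\|f\|_{C_3^1}\le\epsilon\|f\|_{C_4^{1,1/2}}+C\epsilon^{-C}\|f\|_{L^1(\rho\le C/\epsilon)}$.
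\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:core}]
\textbf{Step 1: Barriers.} The function $e^{4\pi\mathcal N*G}$ is comparable to $\br x^2$, and $2\pi x\cdot\nabla\mathcal N*G=1-e^{-|x|^2/4}$. The function $\mathcal N*(\tilde G-G)$ obeys the bound imposed on $\varphi$, with $C\delta_0$ in place of $\delta_1$. This gives the first three inequalities in (i) for small $\delta_1$ and $\delta_0\le\delta_1$. They imply the last two outside a fixed ball, and also $-\cL e^{-c\Theta}\ge e^{-c\Theta}$ there, for a small $c>0$. Choose $\chi$ so large on this ball that all three inequalities hold everywhere once $\chi$ is included. Then decrease $\delta_0$ so that $\tilde G\ge G/2$ on $\supp\chi$.

In (ii), put $\mathsf b=\Gamma\nabla^\perp\Psi$. Eventually
\[
0\le(\chi-\cL+\mathsf b\cdot\nabla)\tilde G=\chi\tilde G+f\le C\chi .
\]
Since $\mathsf b\cdot\nabla\Theta=0$, Lemma \ref{lem:linear}(i) gives $0\le\tilde G\le Ce^{-c\Theta}$. The bound for $\nabla\tilde G$ is the interior gradient estimate.

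\textbf{Step 2: Compactness.} Multiply the equation by $\tilde G^{s-1}$, where $1<s\le2$. The drift $\mathsf b$ drops out, and
\begin{equation}\label{eq:Ls}
\int|\nabla\tilde G^{s/2}|^2=\frac s4\int\tilde G^s+o(1).
\end{equation}
In particular $\nabla\tilde G$ is bounded in $L^2$. Also $|\Delta\tilde G+(x/2-\mathsf b)\cdot\nabla\tilde G|\le C$. Testing with truncations of $\tilde G$ on a disc $D_r$ of radius $r$, as in Stampacchia's maximum principle, gives
\[
\operatorname{osc}_{D_r}\tilde G\le\operatorname{osc}_{\partial D_r}\tilde G+Cr^2,
\]
with $C$ independent of $\mathsf b$. For each centre and small $\epsilon$, the $L^2$ bound on the gradient yields $r\in(\epsilon,\sqrt\epsilon)$ with $\operatorname{osc}_{\partial D_r}\tilde G\le C|\log\epsilon|^{-1/2}$. So the sequence is equicontinuous, and a subsequence converges in $C_5$ to some $G_\infty\ge0$ of integral one.

\textbf{Step 3: The limit.} Multiplying the equation by $x$ shows that $\int xG_\infty=0$. Multiplying it by $\Psi$ removes the drift, and gives $\int\tilde G(\Delta\Psi-\frac12x\cdot\nabla\Psi)\to0$. By symmetrization, $\int\tilde G\,x\cdot\nabla\mathcal N*\tilde G=1/4\pi$. Hence
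\begin{equation}\label{eq:L2}
\|G_\infty\|_{L^2}^2=\frac1{8\pi}.
\end{equation}
The planar logarithmic Sobolev inequality states that $\int F^2\log F^2\le\log\big(\frac1{\pi e}\int|\nabla F|^2\big)$ when $\|F\|_{L^2}=1$, with equality only if $|F|=Ce^{-a|x-x_0|^2}$ \cite{Ca}. Apply it to a multiple of $G_\infty^{s/2}$. By \eqref{eq:Ls} and lower semicontinuity,
\[
\frac d{ds}\log\|G_\infty\|_{L^s}\le\frac1{s^2}\log\frac s{4\pi e}.
\]
Integration over $1<s<2$ gives $\|G_\infty\|_{L^2}^2\le1/8\pi$. By \eqref{eq:L2}, equality holds for almost every $s$. So $G_\infty$ is a Gaussian, and its integral, centre and $L^2$ norm show that $G_\infty=G$.
\end{proof}

\end{document}
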